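\documentclass{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\comp}{\operatorname{comp}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}

\title[Resonances for almost every coupling constant]
{The Resonance Counting Function for Almost Every Multiple of a Real Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d\geq3$ be odd and let $V\neq0$ be a real, continuous, compactly supported
potential on $\R^d$. For all $z$ outside a set of Hausdorff dimension zero, we
prove that $-\Delta+zV$ has at least $cr^d$ resonances of modulus less than $r$
when $r$ is large. If $V$ is merely bounded, the same holds with $(r/\log r)^d$
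in place of $cr^d$. If $V$ is continuous, even and of one sign, no real $z\neq0$
is exceptional.
\end{abstract}
\maketitle

\section{Introduction}

This paper shows that every nonzero real, bounded, compactly supported potential,
once multiplied by a typical constant, has a resonance counting function of
maximal order. For continuous potentials we obtain the optimal lower bound itself.
Throughout, $d\geq3$ is odd. Let $V\in L^\infty_{\comp}(\R^d;\C)$, and let
$\chi\in C_c^\infty(\R^d)$ satisfy $\chi V=V$. The operators
$\chi(-\Delta+V-\lambda^2)^{-1}\chi$, defined for large $\Im\lambda$, continue
meromorphically to $\C$. Their poles are the {\it resonances} of $V$. We write
$N_V(r)$ for the number of resonances with $|\lambda|<r$, counted with
multiplicity.

Zworski proved that $N_V(r)\leq C(1+r^d)$ \cite{Z1}, and found asymptotics of this
order for a class of radial potentials \cite{Z2}. It is an open problem whether
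every real $V\neq0$ satisfies
\begin{equation}\label{eq:conj}
N_V(r)\geq cr^d\quad\text{for some $c>0$ and all large $r$;}
\end{equation}
see \cite{DZ,Z4} for background. The known bounds for individual potentials are
much weaker. S\'a Barreto \cite{SB} showed that $\limsup N_V(r)/r>0$ for smooth
real $V\neq0$. Smith and Zworski \cite{SZ} showed that a bounded real $V\ne0$ has
at least one resonance. For potentials of one sign that stay away from zero on a
ball, Lax and Phillips \cite{LP} and Vasy \cite{Va} obtained
$N_V(r)\geq cr^{d-1}$. A complex potential may have no resonances \cite{C2}.

More is known for generic potentials. Christiansen \cite[Theorem 1.1]{C1} proved
that if one member of a holomorphic family satisfies
\begin{equation}\label{eq:order}
\limsup_{r\to\infty}\frac{\log N_V(r)}{\log r}=d,
\end{equation}
then so do all members outside a pluripolar set. She also proved \eqref{eq:order}
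for $zV$, with $z$ outside a polar set, when $V$ is bounded below on $\R^d$ by the
characteristic function of a ball \cite[Theorem 1.2]{C1}. Christiansen and Hislop
\cite{CH} showed that \eqref{eq:order} holds on a dense $G_\delta$ subset of
$L^\infty(K;\R)$ and of $L^\infty(K;\C)$ when the compact set $K$ has interior
points. Following \cite{C3}, Dinh and Vu \cite{DV} obtained exact asymptotics for
generic members of a family supported in a ball, provided that one member has such
asymptotics, as certain radial potentials with a jump do. Recently Cunningham
\cite{Cu} proved that the sharp upper bound for the integrated counting function
is attained, as an upper limit, by Baire typical potentials in a ball.

These generic results require either a potential of one sign or a family that
already contains a potential with many resonances. Our main theorem requires
neither.

\begin{thm}\label{thm:main}
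Let $d\geq3$ be odd and let $V\in L^\infty_{\comp}(\R^d;\R)$. Suppose that on some
ball $V$ or $-V$ is bounded below by a positive constant. Then there are $c>0$ and
a set $E\subset\C$ of Hausdorff dimension zero such that, for each
$z\in\C\setminus E$,
$$N_{zV}(r)\geq cr^d\quad\text{for all sufficiently large } r.$$
\end{thm}

Nothing is assumed about the sign or regularity of $V$ outside the ball. In
particular, every nonzero $V\in C_c(\R^d;\R)$ is covered. At the cost of a
logarithm, the hypothesis can be dropped.

\begin{thm}\label{thm:all}
Let $d\geq3$ be odd and let $V\in L^\infty_{\comp}(\R^d;\R)$ be nonzero. Then there
is a set $E\subset\C$ of Hausdorff dimension zero such that, for each
$z\in\C\setminus E$,
$$N_{zV}(r)\geq (r/\log r)^d\quad\text{for all sufficiently large } r.$$
In particular, $\log N_{zV}(r)/\log r\to d$.
\end{thm}

For one class of potentials we can identify the real exceptional couplings.

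\begin{thm}\label{thm:even}
Let $V$ be as in Theorem \ref{thm:main}. If also $V\geq0$ and $V(-x)=V(x)$ on
$\R^d$, then $zV$ satisfies \eqref{eq:conj} for every real $z\neq0$.
\end{thm}

Thus \eqref{eq:conj} holds, for example, for the characteristic function of a cube
or an ellipsoid. The exponent $d$ in these theorems is optimal. The potential must
be real in the first two, since the resonance-free examples of \cite{C2} can be
smooth and remain resonance-free when multiplied by a constant. We do not obtain
asymptotics, so \cite{DV} gives more for the families to which it applies.

Theorem \ref{thm:all} says that the real potentials violating \eqref{eq:order} meet
{\it every} line through the origin in a set of dimension zero. This set is even
polar, by \cite[Theorem 1.1]{C1}. It follows that the theorem of Christiansen and
Hislop holds for every compact $K$ of positive measure. Indeed, the $G_\delta$
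property follows from \cite[Lemma 2.3]{CH} for a ball containing $K$. Density in
$L^\infty(K;\R)$ follows by taking real $z$ near $1$. Density in $L^\infty(K;\C)$
follows from \cite[Theorem 1.1]{C1}, applied to the line joining a given potential
to a real one satisfying \eqref{eq:order}.

We have not proved \eqref{eq:conj} for every real potential. That would amount to
showing that $0$ is the only real exceptional coupling. Nor have we removed the
logarithm for the potentials not covered by Theorem \ref{thm:main}.

Several ingredients come from earlier work. We follow \cite{C1} in varying the
coupling in the scattering determinant and in starting from a lower bound for a
ball on the imaginary axis. Self-adjointness on that axis was exploited in
\cite{LP,Va}, and exceptional parameters were removed scale by scale in \cite{DV}.
The main new step shows that, for most couplings, adding a potential on the ball
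where $V$ has a sign cannot increase the determinant much. It combines a count of
negative squares, as in the theory of Pontryagin spaces \cite{KL}, with finite
propagation speed, used as in \cite{CGT}. Theorem \ref{thm:all} has a different
proof, which starts from Weyl's law for large coupling. Sj\"ostrand \cite{Sj} used
Weyl asymptotics to produce semiclassical resonances by another method.

\section{Proof of Theorem \ref{thm:main}}\label{s:main}

Write $B_t=\{|x|<t\}$, and fix $B=B_R$ containing the supports of our potentials.
Let $G(\lambda)$ be the continued free resolvent, compressed to $L^2(B)$. It is an
entire family of compact operators with range in $H^2(B)$, and
$(-\Delta-\lambda^2)G(\lambda)F=F$ in $B$. For $\Im\lambda\geq0$,
\begin{equation}\label{eq:G}
\|G(\lambda)\|\leq C_0|\lambda|^{-1},\qquad
\|G(\lambda)\|\leq(\Im\lambda)^{-2}.
\end{equation}
With $(\F_\lambda F)(\omega)=\int_Be^{-i\lambda x\cdot\omega}F(x)\,dx$ for
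$\omega\in S^{d-1}$, we have
\begin{equation}\label{eq:Pi}
\Pi(\lambda):=G(-\lambda)-G(\lambda)
=\frac{\lambda^{d-2}}{2i(2\pi)^{d-1}}\,\F_{-\lambda}^t\F_\lambda .
\end{equation}
These facts can be found in \cite[Section 3.1]{DZ}. For $\tau>0$, put
$G_\pm=G(\pm i\tau)$, $\F=\F_{i\tau}$ and $Jg(\omega)=g(-\omega)$. Then
\begin{equation}\label{eq:imag}
G_--G_+=\Pi(i\tau)=(-1)^{(d-3)/2}\beta\,\F^*J\F,\qquad
\beta=\frac{\tau^{d-2}}{2(2\pi)^{d-1}}.
\end{equation}
In particular $G_-$ is self-adjoint.

Let $q\in L^\infty(B;\C)$. For $\Im\lambda\geq0$ and
$|\lambda|\geq\max(2,2C_0\|q\|_\infty)$, set
\begin{align*}
s_q(\lambda)&=\det\big((I+qG(\lambda))^{-1}(I+qG(-\lambda))\big)\\
&=\det\big(I+(I+qG(\lambda))^{-1}q\,\Pi(\lambda)\big).
\end{align*}
By \eqref{eq:Pi} and cyclicity, this is the determinant of the scattering matrix.
With finitely many exceptions, its zeros in the upper half-plane are the negatives
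of resonances of $q$, with the same multiplicities
(\cite[Section 3]{C1}, \cite{Z3}).

On the disc where it is defined, $z\mapsto s_{zq}(\lambda)$ is holomorphic and
equals $1$ at $z=0$. Its zeros are the points $-1/\mu_j$ in that disc, where
$\mu_j$ are the nonzero eigenvalues of $qG(-\lambda)$, repeated with algebraic
multiplicity. Jensen's formula gives
\begin{equation}\label{eq:jensen}
\frac1{2\pi}\int_0^{2\pi}\log|s_{e^{i\vartheta}q}(\lambda)|\,d\vartheta
=\sum_j\log^+|\mu_j|.
\end{equation}

We denote singular values by $\sigma_1\geq\sigma_2\geq\cdots$ and the trace norm
by $\|\cdot\|_1$. The positive constants $C$ and $c$ may change from line to line.
Our first lemma collects upper bounds of a standard type (compare \cite{Z1}).

\begin{lemma}\label{l:upper}
There is $C=C(d,R)$ such that, for $|\lambda|\geq2$ and
$\kappa=\lceil C|\lambda|^{d-1}\rceil$,
$$\sum_{j>\kappa}\sigma_j(\Pi(\lambda))\leq e^{-|\lambda|}.$$
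If $\lambda=i\tau$, then $G_-$ has at most $\kappa$ eigenvalues outside $[0,1]$.
Moreover, $\log|s_q(\lambda)|\leq C'(d,R)|\lambda|^d$ wherever $s_q$ was defined.
\end{lemma}

\begin{proof}
Let $P_N$ project onto the spherical harmonics of degree at most $N$. Its rank is
$O(N^{d-1})$. The terms of degree at most $N$ in the Taylor series of
$e^{-i\lambda x\cdot\omega}$ are annihilated by $I-P_N$. Multiply the remainder by
a fixed cutoff equal to one on $B$, and estimate it in $H^1$ by Stirling's formula.
For $C_1$ large this gives
\begin{equation}\label{eq:tail}
\|(I-P_N)\F_\lambda F\|\leq e^{-N}\|F\|_{H^{-1}(\R^d)},\qquad N\geq C_1|\lambda|.
\end{equation}
Since $\|\F_{\pm\lambda}\|\leq e^{C|\lambda|}$, we get
$\|\Pi(\lambda)\|\leq e^{C|\lambda|}$, and
$\sigma_j(\Pi(\lambda))\leq e^{C|\lambda|-N}$ for $j>\operatorname{rank}P_N$.
Summing proves the first claim. The last claim then follows from
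$\log|s_q|\leq\sum_j\log(1+2\|q\|_\infty\sigma_j(\Pi))$.

Now take $N=\lceil C_1\tau\rceil$, with $C_1$ large. If $P_N\F F=0$, then
\eqref{eq:imag} and \eqref{eq:tail} give
$$|\langle\Pi(i\tau)F,F\rangle|\leq\tau^{-2}\|F\|_{H^{-1}}^2
\leq\langle G_+F,F\rangle\leq\tau^{-2}\|F\|^2.$$
So $0\leq\langle G_-F,F\rangle\leq\|F\|^2$ on a subspace of codimension
$O(\tau^{d-1})$. The min-max principle proves the remaining claim.
\end{proof}

Next we show that one large value of $s_q$ forces many resonances. We use the
two-constants theorem \cite[Section 4.3]{Ra}. In a half-disc of radius $s$, the
harmonic measure of the curved side, at distance $t$ from the center, is at most
$\frac4\pi\arctan(t/s)\leq2t/s$.

\begin{lemma}\label{l:zeros}
There is $C=C(d,R)$ with the following property. For each $q\in L^\infty(B;\C)$,
all large $r$, and all $\lambda$ with $|\lambda|=r$ and $\Im\lambda\geq0$,
$$\log|s_q(\lambda)|\leq Cr^d\big(r^{-d}N_q(4dr)+r^{-1}\big)^{1-\frac1{2d}}.$$
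\end{lemma}

\begin{proof}
For real $\lambda$, \eqref{eq:G} and \eqref{eq:Pi} give
$\|\Pi(\lambda)\|\leq2C_0/|\lambda|$ and
$\|\Pi(\lambda)\|_1\leq C|\lambda|^{d-2}$. Hence, for $r_0$ large, $s_q$ has a
continuous logarithm of size $O(|\lambda|^{d-2})$ on each real ray
$\pm\lambda\geq r_0$. Choose $r_0$ beyond the finitely many exceptional zeros, and
so that $s_q\neq0$ on $|\lambda|=r_0$. Let
$$\Omega=\{r_0<|\lambda|<4dr,\ \Im\lambda>0\},$$
and let $\gamma$ be the arc of $\partial\Omega$ formed by the two segments and the
inner semicircle. For large $r$, the function $s_q$ has a continuous logarithm on
$\gamma$ of modulus at most $r^{d-1}$.

There are $n\leq N_q(4dr)$ zeros of $s_q$ in $\Omega$. Using a conformal map onto
the disc, write $s_q=be^g$, where $b$ is a Blaschke product of degree $n$. By Lemma
\ref{l:upper} and the maximum principle, $\Re g\leq A:=Cr^d$. On $\gamma$ we have
$|b|=1$, and $\arg b$ varies by at most $2\pi n$. After multiplying $b$ by a
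unimodular constant, we may therefore assume
$$|g|\leq r^{d-1}+2\pi n=:\delta A\quad\text{on }\gamma.$$

If $\delta\geq1$, the lemma follows from $\log|s_q|\leq A$. Otherwise consider
$h=g/(2A-g)$. We have $|h|\leq1$ in $\Omega$ and $|h|\leq\delta$ on $\gamma$. At
$|\lambda|=r$, the harmonic measure of $\gamma$ is at least $1-\frac1{2d}$, so
$|h(\lambda)|\leq\delta^{1-1/(2d)}$. Finally,
$\log|s_q|\leq\Re g=2A\Re\frac h{1+h}\leq2A|h|$.
\end{proof}

The following variant of Cartan's lemma passes from one coupling to nearly all.

\begin{lemma}\label{l:cartan}
For large $k$, let $2^k\leq r_k\leq C2^k$ and $L_k\geq r_k^{d-1/4}$. Let $f_k$ be
holomorphic near the disc $D_k=\{|z|\leq\sqrt{r_k}\}$. Suppose that
$$\max_{D_k}\log|f_k|\leq Cr_k^d,\qquad \max_{|z|\leq2}\log|f_k|\geq L_k,$$
and that $f_k$ has at most $CL_k/\sqrt k$ zeros in $D_k$. Then the set $E$ of $z$
such that $\log|f_k(z)|<L_k/2$ for infinitely many $k$ has Hausdorff dimension
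zero.
\end{lemma}

\begin{proof}
Suppose that the Borel set $E$ has positive dimension. By Frostman's lemma
\cite[Chapter 8]{Ma}, it carries a probability measure $\mathfrak m$, supported in
some disc $|z|\leq A$ with $A\geq2$, such that
$$\sup_{a\in\C}\int|z-a|^{-\alpha}\,d\mathfrak m(z)<\infty
\quad\text{for some }\alpha>0.$$

Fix a large $k$, and a point $|z_0|\leq2$ with $\log|f_k(z_0)|\geq L_k$. Write
$f_k=bg$, where $b$ is the Blaschke product for $D_k$ formed with the zeros
$a_1,\dots,a_n$ of $f_k$ inside $D_k$. The harmonic function $Cr_k^d-\log|g|$ is
nonnegative, and is at most $Cr_k^d$ at $z_0$. For $|z|\leq A$, Harnack's
inequality gives
$$\log|g(z_0)/g(z)|\leq Cr_k^{d-1/2}\leq L_k/4.$$
The formula for the Blaschke factors gives
$$\log|b(z_0)/b(z)|\leq\sum_{j=1}^n\log\Big(2+\frac{4A}{|z-a_j|}\Big)=:n\,u(z).$$
Thus $\log|f_k(z)|<L_k/2$ forces $n\geq1$ and $u(z)\geq L_k/(4n)\geq c\sqrt k$.
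By convexity of the exponential, $\int e^{\alpha u}\,d\mathfrak m\leq C$ uniformly
in $k$. Hence
$$\mathfrak m\{\log|f_k|<L_k/2\}\leq Ce^{-c\alpha\sqrt k}.$$
The Borel--Cantelli lemma gives $\mathfrak m(E)=0$, a contradiction.
\end{proof}

We now work on the imaginary axis. Fix $0<\rho\leq1$ with $B_\rho\subset B$, and
let $W$ be the characteristic function of $B_\rho$. Let $\mathcal Y_\tau$ be the
span of the spherical harmonics whose degree $l$ satisfies
$\rho\tau/32\leq l+d/2-1\leq\rho\tau/16$. For large $\tau$, its even and odd parts
both have dimension at least $c\tau^{d-1}$. The next lemma is a version of a
computation in \cite[Section 5]{C1}.

\begin{lemma}\label{l:ball}
For large $\tau$ we have $\|W\F^*h\|\geq e^{c\tau}\|h\|$ for all
$h\in\mathcal Y_\tau$. Moreover, there is $\zeta=\zeta(\tau)$ with $|\zeta|=1$ and
$\log|s_{\zeta W}(i\tau)|\geq c_1\tau^d$, where $c_1>0$ is independent of $\tau$.
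\end{lemma}

\begin{proof}
If $Y$ is a spherical harmonic of degree $l$ and $\nu=l+d/2-1$, then
$$\F^*Y(x)=(2\pi)^{d/2}(\tau|x|)^{1-d/2}I_\nu(\tau|x|)\,Y(x/|x|).$$
So $W\F^*$ maps an orthonormal basis of spherical harmonics to an orthogonal
family. The power series of the Bessel function gives
$I_\nu(t)\geq(t/2\nu)^\nu$ for $\nu\geq1$. If $Y\in\mathcal Y_\tau$ and
$|x|\geq\rho/2$, it follows that $I_\nu(\tau|x|)\geq4^\nu$. This proves the first
claim.

Since $JY=(-1)^lY$, \eqref{eq:imag} shows that $W\Pi(i\tau)W$ has at least
$c\tau^{d-1}$ singular values larger than $e^{c\tau}$. As $\|G_+\|\leq1$, the same
is true of $WG_-W$. This operator is self-adjoint and has the same nonzero
eigenvalues as $WG_-$. The second claim follows from \eqref{eq:jensen}.
\end{proof}

Resonances are unchanged by translation, and multiplying $V$ by a nonzero real
constant only rescales $E$. For the rest of this section we may therefore assume
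$$V\geq1\quad\text{on }B_{3\rho}\subset B.$$
On this ball, solutions with different couplings are linearly independent in a
quantitative sense.

\begin{lemma}\label{l:indep}
Let $0<\epsilon\leq1$ and $z_j=it_j$, where $t_1,\dots,t_M\in[1,2]$ are at mutual
distance at least $\epsilon$. Suppose that $\phi_j\in H^2(B)$ and
$(-\Delta+\tau^2+z_jV)\phi_j=f_j$ in $B$. Then
$$\sum_j\|W\phi_j\|\leq\Big(\frac{CM^2}\epsilon\Big)^M
\Big(\Big\|\sum_j\phi_j\Big\|+\sum_j\|f_j\|\Big),$$
where the norms are those of $L^2(B)$, and $C$ depends only on $\rho$ and
$\|V\|_\infty$.
\end{lemma}

\begin{proof}
Let $\widetilde V=V$ on $B_{3\rho}$ and $\widetilde V=1$ elsewhere. The operator
$\mathcal L=\widetilde V^{-1}(-\Delta+\tau^2)$, with domain $H^2(\R^d)$, is
self-adjoint and nonnegative on $L^2(\R^d,\widetilde V\,dx)$. Since
$\widetilde V\geq1$, the usual estimate for the energy density
$\widetilde V|u_t|^2+|\nabla u|^2+\tau^2|u|^2$ shows that $\cos(t\sqrt{\mathcal L})$
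propagates supports with speed at most one.

Suppose that $\psi$ is entire, that $\psi(x)=O(1/(1+x))$ for $x\geq0$, and that
$\psi(\xi^2)$ has exponential type at most $\rho$. By the Paley--Wiener theorem,
$\psi(\mathcal L)$ is a superposition of the operators $\cos(t\sqrt{\mathcal L})$
with $|t|\leq\rho$. It therefore maps $L^2(B_\rho)$ to $H^2$ functions supported in
$\overline B_{2\rho}$.

Fix an index $m$, put $a=\rho/(2M)$, and define
$$\eta(x)=\Big(\frac{\sin a\sqrt x}{a\sqrt x}\Big)^{2M},\qquad
\psi(x)=\frac{\eta(x)}{\eta(-z_m)}\prod_{j\neq m}\frac{x+z_j}{z_j-z_m},\qquad
\psi_j(x)=\frac{\psi(x)-\delta_{jm}}{x+z_j}.$$
These functions are entire, because $\psi(-z_j)=\delta_{jm}$. As functions of
$\xi=\sqrt x$, they have type at most $\rho$. We have $|\eta(-z_m)|\geq4^{-M}$.
For $x\geq0$, we have $\eta(x)(x+2)^M\leq(2+a^{-2})^M$ and
$|x+z_j|\geq(1+x)/2$. Hence
$$|\psi(x)|+|\psi_j(x)|\leq\frac{(CM^2/\epsilon)^M}{1+x},\qquad x\geq0.$$

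Let $h=W\overline{\phi_m}$, $v=\psi(\mathcal L)h$ and $v_j=\psi_j(\mathcal L)h$.
Then $v$ and $v_j$ are supported in $\overline B_{2\rho}$, have norm at most
$(CM^2/\epsilon)^M\|h\|$, and satisfy $(\mathcal L+z_j)v_j=v-\delta_{jm}h$.
Integration by parts gives
$$\int f_jv_j=\int\phi_j\,(-\Delta+\tau^2+z_jV)v_j
=\int V\phi_j\,(v-\delta_{jm}h).$$
Summing over $j$, we obtain
$$\|W\phi_m\|^2\leq\int V\phi_mh
=\int Vv\sum_j\phi_j-\sum_j\int f_jv_j.$$
Apply the Cauchy--Schwarz inequality, divide by $\|h\|=\|W\phi_m\|$, and sum
over $m$.
\end{proof}

The operator $I+itVG_-$ is invertible for all but finitely many $t\in[1,2]$. For
these $t$, put
$$Q(t)=WG_-(I+itVG_-)^{-1}W.$$
This is the continued resolvent of $-\Delta+itV$ at $-i\tau$, localized to
$B_\rho$. For the zero potential the corresponding operator has $c\tau^{d-1}$
exponentially large singular values. The next lemma shows that this does not happen
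for most $t$. It is here that we use that $V$ is real.

\begin{lemma}\label{l:key}
For large $\tau$, there is a set $X_\tau\subset[1,2]$ of measure at most
$C\tau^{-2}$ such that, for $t\in[1,2]\setminus X_\tau$, the operator $Q(t)$ is
defined and
$$\sum_{j\leq\kappa}\log\big(1+\sigma_j(Q(t))\big)\leq C\tau^{d-1}\log^2\tau.$$
Here $\kappa$ is the integer of Lemma \ref{l:upper} for $\lambda=i\tau$.
\end{lemma}

\begin{proof}
Let $\epsilon=\tau^{-2d}$, and let $\Gamma_M=(CM^2/\epsilon)^M\geq1$ be the
constant in Lemma \ref{l:indep}. We claim that if $nM>\kappa$, there are no $M$
points $t_j\in[1,2]$, at mutual distance at least $\epsilon$, such that
\begin{equation}\label{eq:bad}
\sigma_n(Q(t_j))>4\Gamma_M^2,\qquad j=1,\dots,M.
\end{equation}

Suppose there are. For each $j$, choose an $n$-dimensional subspace of
$L^2(B_\rho)$ on which $\|Q(t_j)f\|>4\Gamma_M^2\|f\|$ for $f\neq0$. For $f_j$ in
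this subspace, put
$$F_j=(I+it_jVG_-)^{-1}f_j,\qquad\phi_j=G_-F_j,\qquad F=\sum_jF_j.$$
Then $F_j=f_j-it_jV\phi_j$. Consequently $(-\Delta+\tau^2+it_jV)\phi_j=f_j$, and
$W\phi_j=Q(t_j)f_j$. Since $nM>\kappa$, we can choose the $f_j$, not all zero, so
that $F$ is orthogonal to every eigenvector of $G_-$ with eigenvalue outside
$[0,1]$. For this choice,
\begin{equation}\label{eq:pos}
\Big\|\sum_j\phi_j\Big\|^2=\|G_-F\|^2\leq\langle G_-F,F\rangle.
\end{equation}

Because $G_-$ is self-adjoint and $V$ is real, we have the two expressions
\begin{align*}
\langle G_-F_j,F_k\rangle&=\langle\phi_j,F_k\rangle
=\langle\phi_j,f_k\rangle+it_k\langle V\phi_j,\phi_k\rangle,\\
\langle G_-F_j,F_k\rangle&=\langle F_j,\phi_k\rangle
=\langle f_j,\phi_k\rangle-it_j\langle V\phi_j,\phi_k\rangle.
\end{align*}
Eliminating the term containing $V$ gives
\begin{equation}\label{eq:gram}
\langle G_-F_j,F_k\rangle
=\frac{t_j\langle\phi_j,f_k\rangle+t_k\langle f_j,\phi_k\rangle}{t_j+t_k}.
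\end{equation}
The right side involves only the values of the $\phi_j$ on $B_\rho$. Set
$a=\sum_j\|f_j\|$ and $b=\sum_j\|W\phi_j\|$. By \eqref{eq:pos} and
\eqref{eq:gram}, $\|\sum_j\phi_j\|^2\leq2ab$. Lemma \ref{l:indep} now yields
$$b\leq\Gamma_M\big(\sqrt{2ab}+a\big)\leq\tfrac12b+2\Gamma_M^2a.$$
Thus $b\leq4\Gamma_M^2a$. This contradicts the choice of the subspaces, and proves
the claim.

For $1\leq n\leq\kappa$, take $M_n=\lfloor\kappa/n\rfloor+1$. By the claim, the set
of $t$ with $\sigma_n(Q(t))>4\Gamma_{M_n}^2$ is covered by fewer than $M_n$
intervals of length $2\epsilon$. Let $X_\tau$ be the part of $[1,2]$ covered by all
these intervals, together with the finitely many points where $Q$ is undefined. Its
measure is at most $2\epsilon\kappa(\kappa+1)\leq C\tau^{-2}$. Off $X_\tau$ we have
$$\log\big(1+\sigma_n(Q(t))\big)\leq CM_n\log\tau\leq C\,\frac\kappa n\log\tau.$$
Summing over $n\leq\kappa$ completes the proof.
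\end{proof}

\begin{lemma}\label{l:compare}
If $\tau$ is large, $t\in[1,2]\setminus X_\tau$ and $|\zeta|=1$, then
$$\log|s_{itV+\zeta W}(i\tau)|\leq\log|s_{itV}(i\tau)|+C\tau^{d-1}\log^2\tau.$$
\end{lemma}

\begin{proof}
Put $q=itV$. If $I+qT$ is invertible, write $Q_T=WT(I+qT)^{-1}W$. Thus
$Q:=Q_{G_-}$ is $Q(t)$, and $Q_+:=Q_{G_+}$ has norm at most $1/2$ for large $\tau$.
Apply the factorization
$$I+(q+\zeta W)T=\big(I+\zeta WT(I+qT)^{-1}\big)(I+qT)$$
with $T=G_\pm$. By cyclicity of the determinant,
\begin{equation}\label{eq:ratio}
s_{q+\zeta W}(i\tau)
=s_q(i\tau)\det\big(I+\zeta(I+\zeta Q_+)^{-1}(Q-Q_+)\big).
\end{equation}
By Lemma \ref{l:upper}, there is an operator $T_0$ with
$\operatorname{rank}(G_--T_0)\leq\kappa$ and $\|T_0-G_+\|_1\leq e^{-\tau}$. The
identity
$$Q_T-Q_{T'}=W(I+T'q)^{-1}(T-T')(I+qT)^{-1}W$$
shows that $\operatorname{rank}(Q-Q_{T_0})\leq\kappa$ and
$\|Q_{T_0}-Q_+\|_1\leq1$. Therefore $\sum_{j>\kappa}\sigma_j(Q-Q_+)\leq1$. The
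logarithm of the modulus of the last determinant in \eqref{eq:ratio} is thus at
most
$$\sum_j\log\big(1+2\sigma_j(Q-Q_+)\big)
\leq2+\sum_{j\leq\kappa}\log\big(2+2\sigma_j(Q)\big).$$
Now apply Lemma \ref{l:key}.
\end{proof}

It remains to put the lemmas together.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\tau_k=2^k$, take $\zeta_k=\zeta(\tau_k)$ from Lemma \ref{l:ball}, and put
$$f_k(z)=s_{zV+\zeta_kW}(i\tau_k).$$
For $|z|\leq c\tau_k$, this function is holomorphic and
$\log|f_k|\leq C\tau_k^d$. Also $\log|f_k(0)|\geq c_1\tau_k^d$. By Jensen's
formula, $f_k$ has at most $C\tau_k^d/k$ zeros in $|z|\leq\sqrt{\tau_k}$. So Lemma
\ref{l:cartan} applies with $r_k=\tau_k$ and $L_k=c_1\tau_k^d$. For almost every
$t\in[1,2]$, it gives $\log|f_k(it)|\geq c_1\tau_k^d/2$ for all large $k$.

The measures of the sets $X_{\tau_k}$ are summable. We can therefore fix such a $t$
that lies in only finitely many of them. By Lemma \ref{l:compare},
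$$\log|s_{itV}(i\tau_k)|\geq c_1\tau_k^d/4\quad\text{for all large }k.$$

Now apply Lemma \ref{l:cartan} to the functions $z\mapsto s_{zV}(i\tau_k)$, with
$L_k=c_1\tau_k^d/4$. They equal $1$ at the origin, so their zeros are counted as
before. We obtain a set $E$ of dimension zero such that, for $z\notin E$ and all
large $k$,
$$\log|s_{zV}(i\tau_k)|\geq c_1\tau_k^d/8.$$
Lemma \ref{l:zeros} gives $N_{zV}(4d\tau_k)\geq c\tau_k^d$ for large $k$, with $c$
independent of $z$. Since $N_{zV}$ is nondecreasing, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{thm:all}}

We may assume that $\|V\|_\infty\leq1$. List the eigenvalues $\mu_j(\lambda)$ of
$VG(\lambda)$ with algebraic multiplicity and in order of decreasing modulus,
adding zeros if necessary. Define
$$p_m(\lambda)=\sum_{j\leq m}\log|\mu_j(\lambda)|,\qquad
\theta(r)=\max_{|\lambda|=r}\sum_j\log^+|\mu_j(\lambda)|.$$
The number $e^{p_m(\lambda)}$ is the spectral radius of the $m$th exterior power of
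$VG(\lambda)$. By Vesentini's theorem \cite[Section 6.4]{Ra}, $p_m$ is subharmonic
on $\C$. For large $r$, \eqref{eq:G} shows that the sum defining $\theta(r)$
vanishes when $\Im\lambda\geq0$. Thus \eqref{eq:jensen} and Lemma \ref{l:upper}
give $\theta(r)\leq Cr^d$.

\begin{lemma}\label{l:theta}
For large $r$,
$$\theta(r)\geq cr^d(\log r)^{1-d}.$$
Moreover, if $|\lambda|=r$ and $\Im\lambda\leq0$, then at most
$2\theta(16r)/\log r$ of the $\mu_j(\lambda)$ have modulus at least $r^{-1/2}$.
\end{lemma}

\begin{proof}
Let $1\leq Y\leq s/16$, and consider the domain
$\{|\lambda|<s,\ \Im\lambda<Y\}$. On its straight side, \eqref{eq:G} gives
$p_m\leq-2m\log Y$. On its curved side, $p_m\leq\theta(s)$. The domain contains the
lower half-disc with center $iY$ and radius $s/2$. Hence, at points with
$|\lambda|\leq Y$, the harmonic measure of the curved side is at most
$\delta=8Y/s$. The two-constants theorem gives
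\begin{equation}\label{eq:two}
p_m(\lambda)\leq\delta\,\theta(s)-2(1-\delta)\,m\log Y,
\qquad|\lambda|\leq Y,\ \Im\lambda\leq0.
\end{equation}

The nonzero $\mu_j(0)$ are the nonzero eigenvalues of the self-adjoint operator
$(-\Delta)^{-1/2}V(-\Delta)^{-1/2}$. Weyl's law for large coupling
\cite[Theorem XIII.80]{RS} states that the number of negative eigenvalues of
$-\Delta\pm tV$ is $(c_d\int V_\mp^{d/2}+o(1))\,t^{d/2}$ as $t\to\infty$, where
$c_d>0$. By the Birman--Schwinger principle, $|\mu_j(0)|\geq cj^{-2/d}$ for all
$j$. So
$$p_m(0)\geq-\tfrac2d\,m\log m-Cm.$$
Use \eqref{eq:two} at $\lambda=0$, with $s=r$ and $Y=r/\log r$. Then
$2\delta\log Y\leq16$, and we find
$$\frac{8\,\theta(r)}{\log r}\geq m\Big(2\log Y-\frac2d\log m-C-16\Big).$$
If $m=\lfloor cY^d\rfloor$ with $c$ small, the right side is at least $m$. This
proves the first claim.

For the second, take $Y=r$ and $s=16r$ in \eqref{eq:two}, so that
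$p_m(\lambda)\leq\theta(16r)-m\log r$. If $|\mu_m(\lambda)|\geq r^{-1/2}$, then
also $p_m(\lambda)\geq-\frac12m\log r$. Hence $m\leq2\theta(16r)/\log r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
For each large $k$, there is $r_k\in\{2^k16^j:0\leq j<2d\}$ with
\begin{equation}\label{eq:doubling}
\theta(16r_k)\leq\sqrt k\,\theta(r_k).
\end{equation}
Otherwise Lemma \ref{l:theta} would give
$\theta(16^{2d}2^k)\geq k^d\theta(2^k)\geq ck2^{kd}$, contradicting
$\theta(r)\leq Cr^d$.

Choose $\lambda_k$ attaining the maximum that defines $\theta(r_k)$. Necessarily
$\Im\lambda_k<0$. Put $f_k(z)=s_{zV}(-\lambda_k)$ and $L_k=\theta(r_k)$. By
\eqref{eq:jensen}, $\max_{|z|\leq1}\log|f_k|\geq L_k$. The zeros of $f_k$ are the
points $-1/\mu_j(\lambda_k)$. By Lemma \ref{l:theta} and \eqref{eq:doubling}, at
most $CL_k/\sqrt k$ of them lie in $|z|\leq\sqrt{r_k}$.

Lemma \ref{l:cartan} now gives a set $E$ of dimension zero such that, for
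$z\notin E$ and all large $k$,
$$\log|s_{zV}(-\lambda_k)|\geq cr_k^d(\log r_k)^{1-d}.$$
By Lemma \ref{l:zeros},
$$N_{zV}(4dr_k)\geq cr_k^d(\log r_k)^{-b},\qquad b=\frac{2d(d-1)}{2d-1}<d.$$
Since $2^k\leq r_k\leq16^{2d}2^k$ and $N_{zV}$ is nondecreasing, we have
$N_{zV}(r)\geq(r/\log r)^d$ for all large $r$.
\end{proof}

\section{Proof of Theorem \ref{thm:even}}

We keep the origin at the center of symmetry. After rescaling $z$, we may assume
that $V\geq1$ on $x_0+B_\rho$, with $\rho\leq1$. Fix a real $z\neq0$.

The operators defining $s_{zV}$ commute with the reflection $x\mapsto-x$. So
$s_{zV}$ is the product of a determinant on even functions and a determinant on odd
functions. Each factor obeys the estimates used to prove Lemma \ref{l:zeros}, and
its zeros are zeros of $s_{zV}$. That lemma therefore holds for each factor, and it
suffices to bound one factor from below by $e^{c\tau^d}$ at $\lambda=i\tau$.

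The operator $\F$ preserves parity, and $J=\pm1$ on even and odd functions
respectively. By \eqref{eq:imag}, we have $z\Pi(i\tau)=|z|\beta\F^*\F$ on functions
of one parity, which does not depend on $\tau$. We restrict all operators to that
parity, and call the corresponding factor $\tilde s$. For large $\tau$,
$$(I+zVG_+)^{-1}V=V^{1/2}\big(I+zV^{1/2}G_+V^{1/2}\big)^{-1}V^{1/2}\geq\tfrac12V$$
as self-adjoint operators. By cyclicity and the min-max principle,
\begin{equation}\label{eq:even}
\tilde s(i\tau)\geq\det\big(I+\tfrac12|z|\beta\,\F V\F^*\big).
\end{equation}

Let $h\in\mathcal Y_\tau$ have the chosen parity, and put
$g(\omega)=h(\omega)/\cosh(\tau x_0\cdot\omega)$. Then $g$ has the same parity and
$\|g\|\leq\|h\|$. For $x\in B_\rho$,
$$\F^*g(x_0+x)=\int_{S^{d-1}}e^{\tau x\cdot\omega}
\big(1+\tanh(\tau x_0\cdot\omega)\big)h(\omega)\,d\omega.$$
The two terms on the right have opposite parities in $x$, so they are orthogonal in
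$L^2(B_\rho)$. Lemma \ref{l:ball} gives
$$\langle\F V\F^*g,g\rangle\geq\|W\F^*h\|^2\geq e^{2c\tau}\|g\|^2.$$
These functions $g$ form a space of dimension at least $c\tau^{d-1}$. Hence the
nonnegative operator $\F V\F^*$ has at least that many eigenvalues of size
$e^{2c\tau}$ or more. By \eqref{eq:even}, $\log\tilde s(i\tau)\geq c\tau^d$ for all
large $\tau$. Lemma \ref{l:zeros} now gives \eqref{eq:conj} for $zV$. \qed

\end{document}
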